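\documentclass[12pt]{amsart}

\title[Frobenius Towers and the Period--Index Problem]{Relative Frobenius Towers and the Period--Index Problem in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=2.5cm]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\newtheorem{con}[defi]{Construction}
\newtheorem{rem}[defi]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
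\newcommand{\BB}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\brd}{\operatorname{Br}_p\!\operatorname{dim}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\begin{abstract}
Let $K$ be a complete discretely valued field of characteristic zero whose residue field has characteristic $p$ and $p$-rank $n$. We prove that the Brauer $p$-dimension of $K$ is $n$ or $n+1$, as conjectured by Bhaskhar and Haase, and we determine which value occurs. For the function field of a curve over $K$, we show that the Brauer $p$-dimension is at most $n+2$. If $p=2$, we also show that its $u$-invariant is at most $2^{n+3}$, as conjectured by Parimala and Suresh. All three upper bounds are attained. The proofs pass to an ultraproduct of valued fields. For odd $p$, we also obtain splitting fields over $K$ from the relative Frobenius tower of a ring modulo $p$ over a polynomial ring, which we lift to characteristic zero.
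\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thedefi}{\Alph{defi}}

Over a field $k$ of characteristic $p$ with $[k:k^p]=p^t$, the Frobenius map controls both division algebras and quadratic forms. By a theorem of Albert, every Brauer class of period $p^e$ is split by $k^{1/p^e}$, so its index divides $p^{et}$. If $p=2$, an anisotropic quadratic form has dimension at most $2^{t+1}$. The purpose of this article is to prove the same two bounds for certain fields of characteristic zero, which have no Frobenius map: complete valued fields of residue characteristic $p$, and function fields of curves over the discretely valued ones.

The number $t$ can be described through a construction of Gabber \cite[Remark 13.6]{Gab04}, in the form given to it by Fink \cite{Fin25}. Elements $s_1,\dots,s_t$ of a ring $R$ make $R/p$ an algebra over $A=\FF_p[x_1,\dots,x_t]$. Writing $\varphi$ for the Frobenius map of $A$, we obtain the \emph{relative Frobenius tower}
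\[
\dots\longrightarrow R/p\otimes_{A,\varphi^2}A\longrightarrow R/p\otimes_{A,\varphi}A\longrightarrow R/p .
\]
If the last map is surjective, then $R/p$ is called \emph{relatively semiperfect} over $A$. In that case the limit of the tower surjects onto $R/p$ and has a $p$-basis of $t$ elements. For a discrete valuation ring whose residue field $\kappa$ has $p$-rank $n$, one can take $t=n+1$, and the limit is $\kappa[[y]]$. Our results say that, in the cases we consider, the fraction field of $R$ obeys the bounds that hold for the fraction field of this limit.

We use the surjectivity in two ways. First, the stages of the tower lift to finite free $R$-algebras
\[
R_e=R[x_1,\dots,x_t]/(x_1^{p^e}-s_1,\dots,x_t^{p^e}-s_t),
\]
and every element of $R$ becomes a $p$-th power modulo $p$ in $R_1$. For odd $p$, this approximate Frobenius map is accurate enough to split Brauer classes. Second, surjectivity survives the passage to an ultraproduct of valued fields, and it bounds the $p$-rank of the residue field of the ultraproduct. Division algebras and anisotropic forms reduce to this residue field without loss of dimension. The second method gives no explicit splitting fields, but it covers $p=2$.

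For central simple algebras we refer to the books \cite{GS06} and \cite{KMRT}, and for valuations on them to the article of Jacob and Wadsworth \cite{JW90}.

\subsection*{Outline and Main Results}
Throughout, $K$ is a complete discretely valued field of characteristic zero with uniformizer $\pi$. Its residue field $\kappa$ has characteristic $p$, and $[\kappa:\kappa^p]=p^n$ is finite.

In Section \ref{sec:tower} we lift the tower and count the elements $s_i$ that are needed. Section \ref{sec:splitting} contains the following analog of Albert's theorem (Theorem \ref{thm:splitting}), together with a version for regular local rings of any dimension (Corollary \ref{cor:regular}).

\begin{thm}
\label{thm:A}
Let $p$ be odd, and let $a_1,\dots,a_n\in\OO_K$ lift a $p$-basis of $\kappa$. Then every class in $\Br(K)[p^e]$ is split by the field $K(a_1^{1/p^e},\dots,a_n^{1/p^e},\pi^{1/p^e})$.
\end{thm}

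In Section \ref{sec:limit} we treat all primes, and valuations that need not be discrete. A complete valued field has \emph{type $t$} if, roughly, every finite subset of its valuation ring lies in the image of a relative Frobenius map in $t$ variables; see Definition \ref{def:type}. The field $K$ has type $n+1$. Proposition \ref{prop:u} and Theorem \ref{thm:local} give the following bounds.

\begin{thm}
\label{thm:B}
Let $E$ be a complete valued field of type $t$. Then every class in $\Br(E)[p]$ has index dividing $p^t$. If $p=2$, then $u(E)\le 2^{t+1}$.
\end{thm}

The main results are proved in Section \ref{sec:main}. The first one computes the Brauer $p$-dimension of $K$ (Theorem \ref{thm:K}).

\begin{thm}
\label{thm:C}
We have $n\le\brd(K)\le n+1$. The value is $n+1$ if and only if there are a finite extension $\kappa'$ of $\kappa$, a class $\beta\in\Br(\kappa')[p]$, and a cyclic extension of $\kappa'$ of degree $p$ over which $\beta$ has index $p^n$.
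\end{thm}

Parimala and Suresh \cite{PS14} proved the upper bound $2n$ for $n\ge1$, and the upper bound $1$ for $n=0$. Bhaskhar and Haase \cite{BH20} obtained $n+1$ for $n\le3$, and they conjectured both inequalities of Theorem \ref{thm:C} for all $n$. The lower bound is due to Chipchakov \cite{Chi22}, and we quote it. Our contribution is the upper bound, which completes the proof of the conjecture, and the criterion for equality.

The second main result concerns curves (Theorem \ref{thm:F}).

\begin{thm}
\label{thm:D}
Let $F$ be the function field of a curve over $K$.
\begin{enumerate}
\item[(i)] We have $n+1\le\brd(F)\le n+2$.
\item[(ii)] If $p=2$, then $u(F)\le 8[\kappa:\kappa^2]$.
\end{enumerate}
\end{thm}

Away from the residue characteristic, bounds of this kind are due to Saltman \cite{Sal97}, Lieblich \cite{Lie11}, and Harbater, Hartmann and Krashen \cite{HHK09}. At the residue characteristic, Parimala and Suresh proved $\brd(F)\le 2n+2$, and they proved (ii) for perfect $\kappa$ \cite{PS14}; for finite $\kappa$ see also Leep \cite{Lee13}. They later showed that $u(F)$ is bounded in terms of $n$ \cite{PS15}. The bound in (ii) is their conjecture; see \cite{PS14,PS15}. These are the best earlier results known to us. For every $n$, the upper bounds in Theorems \ref{thm:C} and \ref{thm:D} are attained (Example \ref{ex:sharp}).

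Besides the tower, several ideas are borrowed. Splitting fields generated by roots of a $p$-basis appear in \cite{PS14}, where roots of order $p^2$ are used for classes of period $p$. Jahnke and Kartas \cite{JK25} use residue fields of ultrapowers to compare a perfectoid field with its tilt. The norm attached to an anisotropic form goes back to Springer, and symmetric powers are a classical tool for bounding the index of a multiple of a Brauer class. The passage from Theorem \ref{thm:B} to Theorem \ref{thm:D} rests on Mehmeti's local--global principle \cite{Meh19}, which extends the patching method of \cite{HHK09}.

\subsection*{Notation and Terminology}
The \emph{$p$-rank} of a field $k$ of characteristic $p$ is $\log_p[k:k^p]$. In a finitely generated extension it grows by the transcendence degree.

We write $\per(\alpha)$ and $\ind(\alpha)$ for the period and the index of a Brauer class $\alpha$. The \emph{Brauer $p$-dimension} $\brd(E)$ of a field $E$ is the least $d\ge0$ such that $\ind(\alpha)$ divides $\per(\alpha)^d$ for every class $\alpha$ of $p$-power period over every finite extension of $E$. The \emph{$u$-invariant} $u(E)$ is the supremum of the dimensions of the anisotropic quadratic forms over $E$.

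A \emph{complete valued field} is a field $E$ of characteristic zero that is complete for a nontrivial nonarchimedean absolute value with $|p|<1$. Its valuation ring is $\OO_E$. The absolute value extends uniquely to every finite-dimensional division algebra $D$ over $E$. We write $\OO_D$ for the unit ball of $D$ and $\overline{D}$ for the residue division algebra. Norms on vector spaces are ultrametric. A basis $e_1,\dots,e_N$ is \emph{orthonormal} if $\|\sum c_ie_i\|=\max|c_i|$ for all scalars $c_i$.

\renewcommand{\thedefi}{\thesection.\arabic{defi}}

\section{Lifting the Relative Frobenius Tower}
\label{sec:tower}
The stages of the relative Frobenius tower over a polynomial ring have an explicit presentation; see \cite[\S4]{Fin25}. This presentation makes sense in any characteristic.

\begin{con}
\label{con:tower}
Let $R$ be a commutative ring, and let $s=(s_1,\dots,s_t)$ be a tuple in $R$. For $e\ge0$ we set
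\[
R_e=R[x_1,\dots,x_t]/(x_1^{p^e}-s_1,\dots,x_t^{p^e}-s_t).
\]
This is a free $R$-module of rank $p^{et}$, and $R_e/p\cong R/p\otimes_{A,\varphi^e}A$. The relative Frobenius map $R_1/p\to R/p$ raises coefficients to the $p$-th power and sends $x_i$ to $s_i$. Its image $(R/p)^p[s]$ consists of the sums $\sum_I c_I^ps^I$, where $I$ runs through $\{0,\dots,p-1\}^t$.
\end{con}

\begin{defi}
We say that $s$ \emph{$p$-generates} $R$ if $(R/p)^p[s]=R/p$, that is, if $R/p$ is relatively semiperfect over $A$. We say that $R$ is \emph{locally $p$-generated by $t$ elements} if every finite subset of $R/p$ lies in $(R/p)^p[s]$ for some tuple $s$ of length $t$.
\end{defi}

\begin{lem}
\label{lem:power}
If $s$ $p$-generates $R$, then every element of $R$ is a $p$-th power modulo $p$ in $R_1$.
\end{lem}
\begin{proof}
If $r\equiv\sum_Ic_I^ps^I$ modulo $pR$, then $r\equiv(\sum_Ic_Ix^I)^p$ modulo $pR_1$.
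\end{proof}

Recall that an $\FF_p$-algebra is \emph{$F$-finite} if its Frobenius map is finite. The following count is standard.

\begin{lem}
\label{lem:generators}
Let $R$ be a Noetherian local ring of residue characteristic $p$ such that $R/p$ is $F$-finite. Let $s$ consist of lifts of a $p$-basis of the residue field together with generators of the maximal ideal. Then $s$ $p$-generates $R$.
\end{lem}
\begin{proof}
Let $S=R/p$, with maximal ideal $\mm$. The subring $S^p[s]$ surjects onto $S/\mm$ and contains generators of $\mm$. Hence $S^p[s]+\mm^j=S$ for all $j$. For large $j$, the ideal $\mm^j$ lies in the ideal generated by the $p$-th powers of the elements of $\mm$. The claim now follows from Nakayama's lemma, applied to $S$ as a finite module over itself through the Frobenius map.
\end{proof}

\begin{ex}
\label{ex:dvr}
The Artinian ring $\OO_K/p$ is $F$-finite because $\kappa$ is. Thus $\OO_K$ is $p$-generated by $(a_1,\dots,a_n,\pi)$, where the $a_i$ lift a $p$-basis of $\kappa$.
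\end{ex}

For a valuation that is not discrete, we only ask for local generators.

\begin{defi}
\label{def:type}
A complete valued field $E$ has \emph{type $t$} if one of the following holds:
\begin{enumerate}
\item[(a)] The valuation is discrete, and the residue field has $p$-rank at most $t-1$.
\item[(b)] The valuation is not discrete, and $\OO_E$ is locally $p$-generated by $t$ elements.
\end{enumerate}
\end{defi}

\begin{prop}
\label{prop:type}
Let $F$ be the function field of a curve over $K$, and let $v$ be a rank one valuation on $F$ extending that of $K$. Then the completion $F_v$ has type $n+2$.
\end{prop}
\begin{proof}
The residue field of $v$ has transcendence degree at most $1$ over $\kappa$. It is therefore a filtered union of fields of $p$-rank at most $n+1$, and so it has $p$-rank at most $n+1$. This settles the discrete case.

Let $V\subset F$ be the valuation ring of $v$. Since $\OO_{F_v}/p=V/p$, it remains to show that $V$ is locally $p$-generated by $n+2$ elements. A finite subset of $V$ lies in a finitely generated $\OO_K$-subalgebra $B\subset V$ with fraction field $F$. The domain $B$ is excellent of dimension at most $2$. By Lipman's theorem \cite{Lip78}, there is a proper birational map $X\to\Spec B$ with $X$ regular.

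By the valuative criterion, $V$ dominates the local ring $R=\OO_{X,x}$ at a point $x$ of the special fiber, and $B\subset R$. The ring $R/p$ is $F$-finite, being essentially of finite type over $\OO_K/p$. Its residue field $\kappa(x)$ has $p$-rank $n+\trdeg_\kappa\kappa(x)$. The dimension inequality gives
\[
\dim R+\trdeg_\kappa\kappa(x)\le\dim\OO_K+\trdeg_KF=2.
\]
As $R$ is regular, Lemma \ref{lem:generators} shows that it is $p$-generated by $n+2$ elements.
\end{proof}

\section{Splitting Brauer Classes along the Tower}
\label{sec:splitting}
For a field containing a primitive $p$-th root of unity $\zeta$, we write $(x,y)$ for the class of the symbol algebra of degree $p$. This symbol is bimultiplicative and satisfies $(x,1-x)=0$. By the theorem of Merkurjev and Suslin \cite{MS82}, the symbols generate the $p$-torsion of the Brauer group.

Lemma \ref{lem:power} leaves an error divisible by $p$ in each entry of a symbol. The next lemma shows that the two errors multiply. It is a case of a familiar property of the unit filtration; compare \cite[\S4]{BK86}.

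\begin{lem}
\label{lem:symbol}
Let $p$ be odd, and let $L$ be a complete valued field containing $\zeta$. Then $(1-a,1-b)=0$ for all $a,b\in p\OO_L$.
\end{lem}
\begin{proof}
We may assume $ab\ne0$. Since $p$ is odd, we have $|ab|\le|p|^2<|p|^{p/(p-1)}$. Hence the binomial series for $(1-ab)^{1/p}$ converges, and $1-ab$ is a $p$-th power. Put
\[
w=\frac{b(1-a)}{1-ab},\qquad\text{so that}\qquad 1-w=\frac{1-b}{1-ab}.
\]
Then $0=(w,1-w)=(b(1-a),1-b)=(1-a,1-b)$.
\end{proof}

\begin{thm}
\label{thm:splitting}
Let $p$ be odd, and let $a_1,\dots,a_n\in\OO_K$ lift a $p$-basis of $\kappa$. Then
\[
K_e=K(a_1^{1/p^e},\dots,a_n^{1/p^e},\pi^{1/p^e})
\]
has degree $p^{e(n+1)}$ over $K$ and splits every class in $\Br(K)[p^e]$.
\end{thm}
\begin{proof}
Apply Construction \ref{con:tower} to $R=\OO_K$ and $s=(a_1,\dots,a_n,\pi)$. The quotient of $R_e$ by $\pi^{1/p^e}$ is the field $\kappa^{1/p^e}$. Hence $R_e$ is a discrete valuation ring with fraction field $K_e$, which gives the degree. Moreover, the tuple $s^{1/p}$ in $K_1$ is of the same kind as $s$. If $K_1$ splits $p^{e-1}\alpha$, then the restriction of $\alpha$ to $K_1$ is killed by $p^{e-1}$. By induction, it therefore suffices to treat $e=1$.

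Suppose first that $\zeta\in K$. By Example \ref{ex:dvr} and Lemma \ref{lem:power}, every unit of $\OO_K$ is a $p$-th power modulo $p$ in $\OO_{K_1}$. Since $\pi$ is a $p$-th power in $K_1$, we obtain
\[
K^\times\subset (K_1^\times)^p\cdot(1+p\OO_{K_1}).
\]
By Lemma \ref{lem:symbol}, every symbol over $K$ splits over $K_1$. Hence so does every class in $\Br(K)[p]$.

In general, let $K'=K(\zeta)$, with uniformizer $\pi'$. The degree $[K':K]$ is prime to $p$. Thus the residue extension is separable, so the $a_i$ still lift a $p$-basis, and the ramification index $m$ is prime to $p$. Choose integers with $mi+pj=1$. Then $\pi^i(\pi')^{pj}$ is a uniformizer of $K'$ that is a $p$-th power in $K_1(\zeta)$. By the first case, $K_1(\zeta)$ splits $\Br(K)[p]$. Since $[K_1(\zeta):K_1]$ is prime to $p$, so does $K_1$.
\end{proof}

The theorem extends to higher dimension by purity. We use it in the following form \cite{Ces19}: for a regular Noetherian domain $R$, the group $\Br(R)$ is the intersection, inside $\Br(\Frac R)$, of the groups $\Br(R_\qq)$ for the primes $\qq$ of height one.

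\begin{cor}
\label{cor:regular}
Let $p$ be odd. Let $R$ be a henselian regular local ring of characteristic zero with residue field $\kappa$, and suppose that $R/p$ is $F$-finite. Let $y_1,\dots,y_d$ be a regular system of parameters such that $p$ is invertible in $R[1/y]$, where $y=y_1\cdots y_d$. Form $R_e$ from the $y_i$ and lifts of a $p$-basis of $\kappa$. Then the map
\[
\Br(R[1/y])[p^e]\longrightarrow\Br(R_e[1/y])
\]
is zero. In particular, these classes have index dividing $p^{e(n+d)}$ over $\Frac R$.
\end{cor}
\begin{proof}
The ring $R_1$ is henselian and regular, with parameters $y_i^{1/p}$ and residue field $\kappa^{1/p}$. As before, we may therefore assume $e=1$. Let $\alpha\in\Br(R[1/y])[p]$, and let $\qq_i\subset R_1$ be the prime generated by $y_i^{1/p}$. Its ramification index over $R$ is $p$.

If $p\notin\qq_i$, then the residue field at $\qq_i$ has characteristic zero. The ramification kills the residue of $\alpha$, so $\alpha$ extends over $\qq_i$.

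If $p\in\qq_i$, then by Lemma \ref{lem:generators} the chosen elements other than $y_i$ contain lifts of a $p$-basis of $\Frac(R/y_i)$. By Theorem \ref{thm:splitting}, the class $\alpha$ splits over the completion of $\Frac R_1$ at $\qq_i$. Hence it extends over $\qq_i$, with trivial image in $\Br(\Frac(R_1/\qq_i))$.

By purity, $\alpha$ extends to a class $\alpha'\in\Br(R_1)$. Choose $i$ with $p\in\qq_i$. Since $R_1/\qq_i$ is regular, $\alpha'$ vanishes in $\Br(R_1/\qq_i)$, and hence over the residue field of $R_1$. As $R_1$ is henselian, $\alpha'=0$.
\end{proof}

\begin{rem}
For $p=2$ we have $|p|^2=|p|^{p/(p-1)}$, and the proof of Lemma \ref{lem:symbol} breaks down. We do not claim Theorem \ref{thm:splitting} in this case. The bound on the index will follow from the next section.
\end{rem}

\section{Passing to a Limit}
\label{sec:limit}
In this section $p$ is arbitrary, and $E$ is a complete valued field of type $t$. We enlarge $E$ until the value group and the defect no longer play a role. The bound $t$ then reappears as a bound on the $p$-rank of the residue field.

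\begin{con}
\label{con:limit}
If $E$ is discretely valued, we choose a uniformizer $\varpi$ and a prime $\ell\ne p$, and we set $\varpi_j=\varpi^{1/\ell^j}$ and $E_j=E(\varpi_j)$ for $j\in\NN$. Otherwise the value group is dense. In that case we set $E_j=E$ and choose elements $\varpi_j\in E$ with $0<|\varpi_j|<1$ and $|\varpi_j|\to1$.

In both cases $[E_j:E]$ is prime to $p$, we have $|\varpi_j|\to1$, and $\OO_{E_j}$ is locally $p$-generated by $t$ elements. In the discrete case, the last assertion is Example \ref{ex:dvr}.

Fix a nonprincipal ultrafilter $\UU$ on $\NN$. Given normed $E_j$-vector spaces $V_j$, we let $\widetilde V$ be the space of bounded sequences $(x_j)\in\prod_jV_j$, modulo those with $\lim_\UU\|x_j\|=0$. It carries the norm $\lim_\UU\|x_j\|$. Taking $V_j=E_j$ gives a valued field $\widetilde E$ containing $E$, and every $\widetilde V$ is a normed vector space over $\widetilde E$.
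\end{con}

\begin{lem}
\label{lem:limit}
The field $\widetilde E$ is complete with value group $\RR_{>0}$, and its residue field $k$ satisfies $[k:k^p]\le p^t$.
\end{lem}
\begin{proof}
The absolute value of $\widetilde E$ is the quotient norm of the supremum norm on the Banach space of bounded sequences. Hence $\widetilde E$ is complete. Since $|\varpi_j|\to1$, every positive real number is a limit of numbers $|\varpi_j|^{m_j}$ with $m_j\in\ZZ$.

Let $S\subset k$ be the image of $\prod_j\OO_{E_j}$. Choosing generators and coefficients separately for each $j$, we see that every finite subset of $S$ lies in $S^p[s]$ for some tuple $s$ of length $t$.

We claim that $k=\Frac S$. Let $x=(x_j)$ satisfy $|x|\le1$. Put $z_j=1$ if $|x_j|\le1$, and $z_j=x_j^{-1}$ otherwise. Then $z=(z_j)$ and $xz$ lie in $\prod_j\OO_{E_j}$, and $|z|=1$. This proves the claim.

Since $y/z=yz^{p-1}/z^p$, it follows that every finite subset of $k$ lies in a subfield $k^p(s_1,\dots,s_t)$. Such a subfield has dimension at most $p^t$ over $k^p$.
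\end{proof}

\begin{lem}
\label{lem:orthonormal}
If every $V_j$ has dimension $N$, then $\widetilde V$ has an orthonormal basis of $N$ elements.
\end{lem}
\begin{proof}
Let $0<c<1$. A finite-dimensional normed space over a complete field has a basis $(e_i)$ with $\|\sum c_ie_i\|\ge c\max\|c_ie_i\|$ for all scalars $c_i$; see \cite[\S2.6]{BGR}. Choose such a basis $(e_{j,i})_i$ of $V_j$ for $c=|\varpi_j|$, and rescale it so that $|\varpi_j|\le\|e_{j,i}\|\le1$. Then
\[
|\varpi_j|^2\max_i|c_i|\le\Big\|\sum_ic_ie_{j,i}\Big\|\le\max_i|c_i|.
\]
Hence bounded sequences have bounded coordinates, and the $N$ sequences $(e_{j,i})_j$ form an orthonormal basis of $\widetilde V$.
\end{proof}

This already suffices for quadratic forms. For discrete valuations the following bound is known; see \cite{MMW91}. The last step of the proof is the usual argument in characteristic $2$.

\begin{prop}
\label{prop:u}
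If $p=2$, then $u(E)\le2^{t+1}$.
\end{prop}
\begin{proof}
Let $q$ be an anisotropic form on an $E$-vector space $V$ of dimension $N$, with polar form $b(x,y)=q(x+y)-q(x)-q(y)$. By Springer's theorem on extensions of odd degree, $q$ stays anisotropic on $V_j=V\otimes_EE_j$.

For linearly independent $x,y\in V_j$, the polynomial $q(y)T^2+b(x,y)T+q(x)$ is irreducible. Its Newton polygon therefore has a single slope, which gives
\[
|b(x,y)|^2\le|q(x)|\,|q(y)|.
\]
This inequality is clear for dependent vectors. Hence $\|x\|=|q(x)|^{1/2}$ is a norm on $V_j$, and $|b(x,y)|\le\|x\|\,\|y\|$.

It follows that $q$ induces a quadratic form on $\widetilde V$ with the same two properties. In an orthonormal basis, this form has coefficients in $\OO_{\widetilde E}$ and takes unit values on vectors of norm $1$. Its reduction $\overline q$ is thus an anisotropic form of dimension $N$ over $k$.

The polar form of $\overline q$ is alternating, so it vanishes on a subspace $U$ of dimension at least $N/2$. The map $\overline q\colon U\to k$ is additive and injective, and $\overline q(cx)=c^2\overline q(x)$. Hence $\dim U\le[k:k^2]\le2^t$.
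\end{proof}

\subsection*{Division Algebras}
The reduction of a division algebra need not be central over $k$, so Albert's theorem does not apply to it directly. In the next three statements we write $M=\widetilde E$, and $D$ is a central division algebra over $M$ of period dividing $p$ that has an orthonormal basis. Thus $\OO_D$ is finite free over $\OO_M$, and $\overline D=\OO_D\otimes_{\OO_M}k$.

Let $Z$ be the center of $\overline D$. By \cite[Proposition 1.7]{JW90}, the extension $Z/k$ is normal, and its automorphism group is a quotient of $|D^\times|/|M^\times|$. This group is trivial by Lemma \ref{lem:limit}. Hence $Z/k$ is purely inseparable.

We first twist $D$ so that its reduction becomes commutative.

\begin{lem}
\label{lem:twist}
There are an Azumaya algebra $\BB$ over $\OO_M$ and a finite free $\OO_M$-algebra $\Lambda$ such that:
\begin{enumerate}
\item[(i)] For $B=\BB\otimes k$, the algebra $B\otimes_kZ$ is Brauer equivalent to $\overline D$ over $Z$.
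\item[(ii)] We have $\Lambda\otimes k\cong Z$.
\item[(iii)] The algebra $D_0=\Lambda\otimes M$ is central simple over $M$, of class $[D]-[\BB\otimes M]$.
\end{enumerate}
If $r=\deg D_0$, then $[Z:k]=r^2$ and $\deg D=r\cdot\ind(B\otimes_kZ)$.
\end{lem}
\begin{proof}
The map $\Br(k)\to\Br(Z)$ is surjective, as Hochschild observed. Indeed, if $k^s$ is a separable closure of $k$, the cokernel embeds in $H^2(k,(Zk^s)^\times/(k^s)^\times)$. This group vanishes, because the coefficients are $p$-primary torsion and $k$ has $p$-cohomological dimension at most $1$.

Choose $B$ as in (i). Since $\OO_M$ is henselian, $B$ lifts to an Azumaya algebra $\BB$. The algebra $\Lambda'=\OO_D\otimes\BB^{\mathrm{op}}$ is finite free over $\OO_M$, and its reduction is a matrix algebra over $Z$. Lift an idempotent matrix of rank one to an idempotent $f\in\Lambda'$. Then $\Lambda=f\Lambda'f$ satisfies (ii) and (iii).

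Comparing ranks gives $[Z:k]=r^2$. The last formula follows from $[D:M]=[\overline D:Z]\,[Z:k]$.
\end{proof}

The next lemma is where the period of $D$ is used. The field $kZ^p$ in its statement is the image of the relative Frobenius map of $Z$ over $k$.

\begin{lem}
\label{lem:symmetric}
Let $Z'=kZ^p$, and let $i$ be the index of $B^{\otimes p}\otimes_kZ'$. Then $[Z':k]\cdot i$ divides $m=\binom{r+p-1}{p}$.
\end{lem}
\begin{proof}
There is a homomorphism $g$ from the symmetric group $S_p$ to the units of $D_0^{\otimes p}$ with the following property \cite[\S10.A]{KMRT}: after a scalar extension that identifies $D_0$ with $\operatorname{End}(V)$, the element $g(\sigma)$ permutes the factors of $V^{\otimes p}$ according to $\sigma$. Put
\[
\varepsilon=\frac1{p!}\sum_{\sigma\in S_p}g(\sigma),\qquad D_1=\varepsilon D_0^{\otimes p}\varepsilon .
\]
Then $D_1$ is a form of $\operatorname{End}(\operatorname{Sym}^pV)$, so it is central simple of degree $m$. Its class is $p[D_0]$, which equals $-p[\BB\otimes M]$ because $p[D]=0$. Writing $b=\deg B$, we obtain
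\[
D_1\otimes_{\OO_M}\BB^{\otimes p}\cong\operatorname{End}_M(W),\qquad\dim_MW=mb^p .
\]

Let $\Sigma\subset\Lambda^{\otimes p}$ be the subalgebra of symmetric tensors. It commutes with every $g(\sigma)$, so $x\mapsto x\varepsilon$ is a homomorphism $\Sigma\to D_1$ of $\OO_M$-algebras. Fix a basis $z_1,\dots,z_{r^2}$ of $\Lambda$. The sums over the $S_p$-orbits of the tensors $z_{a_1}\otimes\dots\otimes z_{a_p}$ form a basis of $\Sigma$. In particular, $\Sigma$ is finite free, and $\Sigma\otimes k$ is the algebra of symmetric tensors in $Z^{\otimes p}$.

Consider the multiplication map $\mu\colon\Sigma\otimes k\to Z$. Its kernel $J$ is nilpotent, since $Z/k$ is purely inseparable. An orbit has size divisible by $p$ unless it consists of a single tensor $z_a^{\otimes p}$. Hence the image of $\mu$ is spanned by the classes of the $z_a^p$, and so it equals $Z'$.

The finite $\OO_M$-algebra $\Sigma\otimes\BB^{\otimes p}$ acts on $W$. The submodule generated by a basis of $W$ is finitely generated and torsion-free over $\OO_M$, so it is free of rank $mb^p$. Let $\overline W$ be its reduction to $k$. Each quotient $J^a\overline W/J^{a+1}\overline W$ is a module over $Z'\otimes_kB^{\otimes p}$. This is a central simple $Z'$-algebra of degree $b^p$ and index $i$, so its simple module has dimension $b^pi$ over $Z'$. Therefore $[Z':k]\,b^pi$ divides $\dim_k\overline W=mb^p$.
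\end{proof}

\begin{prop}
\label{prop:degree}
We have $\deg D\le p^t$. If equality holds, then $\OO_D$ is an Azumaya algebra over $\OO_M$.
\end{prop}
\begin{proof}
Let $\lambda=k^{1/p}$, and form the compositum $Z\lambda$ in the perfect closure of $k$. The $p$-th power map is an isomorphism $Z\lambda\to Z'$ that takes $\lambda$ onto $k$. Its restriction to $k$ is the Frobenius map of $k$, which acts on $\Br(k)$ as multiplication by $p$. Hence
\[
[Z\lambda:\lambda]=[Z':k]\qquad\text{and}\qquad\ind(B\otimes_kZ\lambda)=i .
\]
By Lemma \ref{lem:twist} we have $[Z\lambda:Z]=[Z':k]\,[\lambda:k]/r^2$, and therefore
\[
\deg D=r\cdot\ind(B\otimes_kZ)\le r\,[Z\lambda:Z]\,i=[\lambda:k]\cdot\frac{[Z':k]\,i}{r}.
\]
Here $[\lambda:k]\le p^t$ by Lemma \ref{lem:limit}. The numbers $r$, $[Z':k]$ and $i$ are powers of $p$; for $i$, note that it divides $\deg D$.

If $r=1$, then $m=1$, and Lemma \ref{lem:symmetric} gives $\deg D\le p^t$. In this case $Z=k$, so $\OO_D$ is Azumaya. If $r>1$, then the largest power of $p$ dividing
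\[
m=\frac{r(r+1)\cdots(r+p-1)}{p!}
\]
is $r/p$. Lemma \ref{lem:symmetric} now gives $[Z':k]\,i\le r/p$, and so $\deg D\le p^{t-1}$.
\end{proof}

We now return to the field $E$.

\begin{thm}
\label{thm:local}
Let $D$ be a central division algebra of period $p$ over a complete valued field $E$ of type $t$. Then $\deg D$ divides $p^t$. If $E$ is discretely valued and $\deg D=p^t$, then $D$ has a maximal subfield that is unramified over $E$.
\end{thm}
\begin{proof}
The degree of $D$ is a power of $p$, so $D_j=D\otimes_EE_j$ is a division algebra. Apply Construction \ref{con:limit} to the $D_j$ with their absolute values. By Lemma \ref{lem:orthonormal}, the $\widetilde E$-algebra $\widetilde D$ has an orthonormal basis of $[D:E]$ elements. Its norm is multiplicative, so it is a division algebra. The natural map $D\otimes_E\widetilde E\to\widetilde D$ is injective because its source is simple, and hence it is an isomorphism. The first assertion now follows from Proposition \ref{prop:degree}.

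Suppose that $E$ is discretely valued and $\deg D=p^t$. Then $\OO_{\widetilde D}$ is Azumaya, so it contains an element of reduced trace $1$. We claim that $\OO_D$ does too. Otherwise $|\Trd y|<|y|$ for all $y\in D^\times$. By discreteness, there is then a constant $c<1$ with $|\Trd y|\le c|y|$ on $D$. The group $|D^\times|/|E^\times|$ has $p$-power order, so nonzero elements in different summands of
\[
D_j=\bigoplus_{0\le a<\ell^j}D\varpi_j^a
\]
have different absolute values. Hence $|\Trd y|\le c|y|$ holds on every $D_j$, and thus on $\widetilde D$. This is a contradiction.

Choose $y\in\OO_D$ with $\Trd y=1$. Its reduced characteristic polynomial is a power of an irreducible polynomial over $E$. By Hensel's lemma, its reduction is $f^h$ for a monic irreducible polynomial $f$, where $h\deg f=p^t$. The coefficient of $T^{p^t-1}$ in $f^h$ is $-1$. Hence $p\nmid h$, which forces $h=1$, and $f$ is not a polynomial in $T^p$. Thus $f$ is separable of degree $p^t$, and $E(y)$ is an unramified maximal subfield.
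\end{proof}

\section{Discretely Valued Fields and Function Fields of Curves}
\label{sec:main}
We now prove the main results. We begin with a standard reduction to classes of prime period.

\begin{lem}
\label{lem:reduction}
Let $E$ be any field. If every class of period $p$ over every finite extension of $E$ has index dividing $p^d$, then $\brd(E)\le d$.
\end{lem}
\begin{proof}
Let $\alpha$ have period $p^e$. Then $p^{e-1}\alpha$ is split by an extension of degree dividing $p^d$. Over this extension the period of $\alpha$ divides $p^{e-1}$, and we conclude by induction on $e$.
\end{proof}

We also recall the results of Witt and Nakayama on a complete discretely valued field of any characteristic, with residue field $k$ and uniformizer $\varpi$; see \cite[\S5]{JW90}. The classes split by an unramified extension form a group isomorphic to $\Br(k)\oplus H^1(k,\QQ/\ZZ)$, and this is the whole Brauer group if $k$ is perfect. The pair $(\beta,\chi)$ corresponds to the class $\beta+(\chi,\varpi)$, where $(\chi,\varpi)$ denotes a cyclic algebra. If $k_\chi$ is the cyclic extension defined by $\chi$, then
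\begin{equation}
\ind\big(\beta+(\chi,\varpi)\big)=[k_\chi:k]\cdot\ind(\beta_{k_\chi}).
\tag{$\ast$}
\label{eq:index}
\end{equation}

\begin{thm}
\label{thm:K}
We have $n\le\brd(K)\le n+1$. Moreover, the following are equivalent:
\begin{enumerate}
\item[(i)] $\brd(K)=n+1$.
\item[(ii)] There are a finite extension $\kappa'$ of $\kappa$, a class $\beta\in\Br(\kappa')[p]$, and a cyclic extension of $\kappa'$ of degree $p$ over which $\beta$ has index $p^n$.
\end{enumerate}
\end{thm}
\begin{proof}
The lower bound is the main theorem of \cite{Chi22}. Every finite extension of $K$ has a residue field of $p$-rank $n$, so it has type $n+1$. The upper bound thus follows from Theorem \ref{thm:local} and Lemma \ref{lem:reduction}. For odd $p$ it also follows directly from Theorem \ref{thm:splitting}.

Assume (i). By Lemma \ref{lem:reduction}, some finite extension $K'$ of $K$ carries a class of period $p$ and index $p^{n+1}$. By Theorem \ref{thm:local}, this class is split by an unramified extension. It therefore corresponds to a pair $(\beta,\chi)$ over the residue field $\kappa'$ with $p\beta=0$ and $p\chi=0$. The index of $\beta$ divides $p^n$ by Albert's theorem. Hence \eqref{eq:index} forces $\chi$ to have order $p$ and $\beta$ to have index $p^n$ over $\kappa'_\chi$.

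Conversely, assume (ii). The field $\kappa'$ is the residue field of a finite extension of $K$. Over this extension, \eqref{eq:index} provides a class of period $p$ and index $p^{n+1}$.
\end{proof}

To pass to function fields, we use the following result of Mehmeti \cite[Theorem 3.11 and Corollary 3.18]{Meh19}, stated for our base field. It makes no assumption on the residue characteristic.

\begin{thm}[Mehmeti]
\label{thm:mehmeti}
Let $F$ be the function field of a normal irreducible projective curve over $K$. Let $G$ be a connected rational linear algebraic group over $F$ acting on a smooth $F$-variety $X$. Suppose that $G(L)$ acts transitively on $X(L)$ for every field extension $L/F$ with $X(L)\neq\emptyset$. Then $X(F)\ne\emptyset$ if and only if $X(F_v)\ne\emptyset$ for every nontrivial rank one valuation $v$ on $F$ that either extends the valuation of $K$ or is trivial on $K$.
\end{thm}

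The valuations in this theorem need not be discrete, which is the reason for case (b) of Definition \ref{def:type}.

\begin{thm}
\label{thm:F}
Let $F$ be the function field of a curve over $K$.
\begin{enumerate}
\item[(i)] We have $n+1\le\brd(F)\le n+2$.
\item[(ii)] If $p=2$, then $u(F)\le2^{n+3}=8[\kappa:\kappa^2]$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $v$ be a valuation as in Theorem \ref{thm:mehmeti}. We claim that every class in $\Br(F_v)[p]$ has index dividing $p^{n+2}$, and that $u(F_v)\le2^{n+3}$ if $p=2$.

If $v$ extends the valuation of $K$, then $F_v$ has type $n+2$ by Proposition \ref{prop:type}. The claim then follows from Theorem \ref{thm:local} and Proposition \ref{prop:u}. If $v$ is trivial on $K$, then $F_v\cong K'((x))$ for a finite extension $K'$ of $K$, and $K'$ has type $n+1$. The bound on the index follows from \eqref{eq:index} and Theorem \ref{thm:local}. Since $K'$ has characteristic zero, Springer's theorem on Laurent series fields gives $u(F_v)=2u(K')$. This is at most $2^{n+3}$ by Proposition \ref{prop:u}.

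For (ii), let $q$ be a nondegenerate quadratic form over $F$ of dimension greater than $2^{n+3}$, and let $X$ be its projective quadric. The group $\operatorname{SO}(q)$ is connected, and it is rational by the Cayley parametrization. The transitivity assumption holds by Witt's theorem. By the claim, $X$ has a point over every $F_v$. Hence $q$ is isotropic by Theorem \ref{thm:mehmeti}.

For the upper bound in (i), note that every finite extension of $F$ is again the function field of a curve over $K$. By Lemma \ref{lem:reduction}, it suffices to consider a class $\alpha\in\Br(F)[p]$. Represent it by an algebra $C$ of degree greater than $p^{n+2}$. Let $X$ be the generalized Severi--Brauer variety of right ideals of reduced dimension $p^{n+2}$ in $C$. Then $X(L)\ne\emptyset$ if and only if $\ind(\alpha_L)$ divides $p^{n+2}$; see \cite[\S1.C]{KMRT}. The connected rational group $\operatorname{GL}_1(C)$ satisfies the transitivity assumption. By the claim and Theorem \ref{thm:mehmeti}, the index of $\alpha$ divides $p^{n+2}$.

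For the lower bound, choose a subfield $K(x)\subset F$ with $x$ transcendental, and let $v$ extend its Gauss valuation. Then $F_v$ is discretely valued, with a residue field of $p$-rank $n+1$. By Theorem \ref{thm:K} and Lemma \ref{lem:reduction}, some finite extension $E$ of $F_v$ carries a class of period $p$ and index at least $p^{n+1}$. Adjoining a primitive $p$-th root of unity $\zeta$ changes neither number, so we may assume $\zeta\in E$. By Krasner's lemma, $E$ is the completion of a finite extension $F'$ of $F$ containing $\zeta$. The class is a sum of symbols. Since $(E^\times)^p$ is open, their entries may be taken in $F'$. This gives a class over $F'$ of period $p$ and index at least $p^{n+1}$.
\end{proof}

The following standard examples show that the upper bounds cannot be improved.

\begin{ex}
\label{ex:sharp}
Let $k_0$ be the perfect closure of $\FF_p(z)$, and choose linearly independent characters $\chi_1,\dots,\chi_{n+2}\in H^1(k_0,\ZZ/p)$. The field $\kappa=k_0(y_1,\dots,y_n)$ has $p$-rank $n$. Let $K$ have residue field $\kappa$, let $a_i\in\OO_K$ lift $y_i$, and let $F=K(x)$. We regard the $\chi_i$ as unramified characters of $K$, and we put
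\[
\alpha=\sum_{i=1}^n(\chi_i,a_i)+(\chi_{n+1},\pi)\in\Br(K)[p],\qquad
\alpha'=\alpha+(\chi_{n+2},x)\in\Br(F)[p].
\]
Applying \eqref{eq:index} successively to the completions at $x,\pi,y_n,\dots,y_1$ shows that $\ind(\alpha)=p^{n+1}$ and $\ind(\alpha')=p^{n+2}$.

Now let $p=2$, and let $q$ be the norm form of the quadratic extension of $K$ defined by $\chi_1$. If a form $q'$ over a discrete valuation ring with uniformizer $\varpi$ has anisotropic reduction, then $q'\perp\varpi q'$ is anisotropic over the fraction field. Applying this at $y_1,\dots,y_n,\pi,x$ shows that
\[
\langle1,a_1\rangle\otimes\dots\otimes\langle1,a_n\rangle\otimes\langle1,\pi\rangle\otimes\langle1,x\rangle\otimes q
\]
is anisotropic over $F$. Hence $u(F)=2^{n+3}$.
\end{ex}

\begin{rem}
The restriction to curves enters twice: through resolution of singularities in Proposition \ref{prop:type}, and through Theorem \ref{thm:mehmeti}. We obtain no bound for function fields of higher-dimensional varieties over $K$. In higher dimension, our only result is the local statement of Corollary \ref{cor:regular}.
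\end{rem}

\end{document}
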